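\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\bC}{\mathbb C}
\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{A characterization of the Painlev\'e equations by their reductions modulo primes}
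\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compare an algebraic differential equation of order two with its reductions modulo primes.
We call the equation Fuchs reducible if it has no poles along the general member of a pencil of curves of genus at most one, or no poles at all on a projective surface that is not of general type.
We prove that the equations which are Fuchs reducible modulo infinitely many primes, but not in characteristic zero, are exactly the Painlev\'e equations and the Picard equations, up to birational transformations and algebraic changes of the independent variable.
Nothing is assumed about the degree of the equation, a Hamiltonian structure, or the singularities of the solutions.
It follows that this arithmetic condition implies the Painlev\'e property, and that the set of primes at which an equation is Fuchs reducible is finite or cofinite.
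\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Overview}
An algebraic differential equation can be reduced modulo almost every prime, and one may ask which of its properties are visible in the reductions.
For the property that all solutions are algebraic, this is the conjecture of Grothendieck and Katz, extended to nonlinear equations by Ekedahl--Shepherd-Barron--Taylor \cite{ESBT} and Bost \cite{Bo}.
See \cite{LL} for recent progress in the case of isomonodromy equations.
Here we consider the corresponding question for the reducibility of equations of order two.

For reducibility, the local--global principle fails.
The Painlev\'e equations are irreducible in characteristic zero.
Nevertheless, Joshi--Roffelsen \cite{JR} and Joshi--Lasic Latimer--Roffelsen \cite{JLR} have used Lax pairs to construct first integrals for them in finite characteristic, and \cite{JR} asks whether the level curves have genus one.
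Moduli spaces of connections acquire functions in characteristic $p$ in a similar way \cite{LP}.
For discrete systems, reduction modulo primes has been proposed as a test of integrability \cite{RV, KMTT}.

These results raise the converse problem: \emph{which equations become reducible modulo primes without being reducible in characteristic zero?}
We solve it in order two, for the notion of reducibility in Definition \ref{reducible}.
The answer consists of the Painlev\'e equations and one further family, which goes back to Picard.
Thus the Painlev\'e equations, which were discovered through an analytic condition on their solutions, can be defined by arithmetic alone.
We know of no earlier theorem in this direction.

The difficulty is that the pencils in characteristic $p$ have unbounded degree and live on birational models that depend on $p$, so they cannot be lifted.
Moreover, reduction creates new divisors along which the equation is regular (Example \ref{example}).
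We show that such divisors appear only after a large number of blow-ups, so that pluricanonical forms with poles of bounded order are regular along them.
This turns the arithmetic hypothesis into a numerical condition on one surface in characteristic zero.

\subsection{Summary of main results}
Let $k$ be the algebraic closure of $\bC(t)$ or the separable closure of $\mathbb F_p(t)$, with the derivation $d/dt$.

An \emph{equation} over $k$ is a pair $(L,\partial)$, where $L$ is the function field of a geometrically integral surface over $k$, and $\partial$ is a derivation of $L$ extending $d/dt$.
For example, in characteristic zero an irreducible relation $F(y,y',y'')=0$ of order two with coefficients in $k$ defines an equation with $L=k(y,y',y'')$.
A subring of $L$ is \emph{stable} if $\partial$ preserves it.
A \emph{model} is a regular projective surface $S$ over $k$ with function field $L$.
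A prime divisor $E\subset S$ is a \emph{pole} if $\cO_{S,E}$ is not stable.
There are finitely many poles, and we write $P_S$ for their reduced sum.

\begin{Def}\label{reducible}
An equation is \textbf{Fuchs reducible} if there are a model $S$ and a morphism $f\colon S\to B$ onto a projective variety, with $\dim B\leq1$ and $f_*\cO_S=\cO_B$, such that
\begin{itemize}
\item[(1)] no pole dominates $B$,
\item[(2)] the restriction of $K_S$ to the generic fiber of $f$ is not big.
\end{itemize}
\end{Def}

Suppose that $B$ is a curve.
For $g\in k(B)$, the function $\partial g$ is regular on the generic fiber, so $k(B)$ is stable.
The equation then splits into two equations of order one.
The second of them has genus at most one and satisfies the algebraic form of Fuchs's condition for the absence of movable branch points \cite{Mat}.
In characteristic zero, it is solved by a Riccati equation or by elliptic functions.
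If $B$ is a point, then $P_S=0$, and in characteristic zero the solutions depend birationally on their initial values; see \cite{Bu}.

\begin{Def}\label{exceptions}
Let $k=\overline{\bC(t)}$.
\begin{itemize}
\item[(1)] An equation is a \textbf{Painlev\'e equation} if, for some nonconstant $s\in k$, the pair $(L,\partial/s')$ is defined by one of the Hamiltonian systems
\[
P_{\rm VI},\ P_{\rm V},\ P_{\rm III}^{D_6},\ P_{\rm III}^{D_7},\ P_{\rm III}^{D_8},\ P_{\rm IV},\ P_{\rm II},\ P_{\rm I}
\]
of \cite{Sa, OKSO}, with independent variable $s$ and arbitrary complex parameters.
\item[(2)] An equation is a \textbf{Picard equation} if $L=k(G)$, where $G$ is the universal vector extension of an elliptic curve over $k$ with nonconstant $j$-invariant, and $\partial$ has no pole on $G$.
\end{itemize}
\end{Def}

In classical notation (cf.\ \cite{Man}), the Picard equations are
\[
\Big(s(1-s)\frac{d^2}{ds^2}+(1-2s)\frac{d}{ds}-\frac14\Big)\int_\infty^y\frac{dx}{\sqrt{x(x-1)(x-s)}}=h(s),
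\]
with $h$ an algebraic function.
We use only the description in Definition \ref{exceptions}.

An equation over $\overline{\bC(t)}$ can be defined over a ring $A$ which is \'etale over $R[t]$, where $R\subset\bC$ is a finitely generated ring.
We may assume that the fibers of $\Spec A\to\Spec R$ are geometrically integral.
For a maximal ideal $\fp\subset R$, let $k_\fp$ be a separable closure of the fraction field of $A/\fp A$.
After localizing $R$, we obtain an equation $(L_\fp,\partial)$ over $k_\fp$ for every $\fp$.

The phrase \emph{almost all $\fp$} refers to a nonempty open subset of $\Spec R$.
If the equation is defined over a number field, we take $R$ to be a localization of its ring of integers.
A Zariski dense set of $\fp$ is then just an infinite set of primes.
By Chevalley's theorem, conditions (1) and (2) below do not change when $R$ and $A$ are enlarged, and we enlarge them freely.

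\begin{Thm}\label{main}
For an equation $(L,\partial)$ over $\overline{\bC(t)}$, the following conditions are equivalent.
\begin{itemize}
\item[(1)] $(L_\fp,\partial)$ is Fuchs reducible for a Zariski dense set of $\fp$.
\item[(2)] $(L_\fp,\partial)$ is Fuchs reducible for almost all $\fp$.
\item[(3)] $(L,\partial)$ is Fuchs reducible, or a Painlev\'e equation, or a Picard equation.
\end{itemize}
The three cases in (3) are mutually exclusive.
\end{Thm}

\begin{Cor}\label{consequences}
Consider an equation defined over a number field.
\begin{itemize}
\item[(1)] The set of primes at which it is Fuchs reducible is finite or cofinite.
\item[(2)] Suppose that this set is infinite, and that the equation is not Fuchs reducible over $\overline{\bC(t)}$.
Then it has the Painlev\'e property: in suitable birational coordinates, all solutions continue meromorphically along every path avoiding a fixed finite set.
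\item[(3)] An equation $y''=Q(t,y,y')$, with $Q$ rational in $y,y'$ and algebraic in $t$, satisfies the hypotheses of (2) if and only if it is a Painlev\'e equation.
\end{itemize}
\end{Cor}

The main content of Theorem \ref{main} is the implication (1)$\Rightarrow$(3).
Its last step uses the description of the Painlev\'e equations by rational surfaces, which is due to Okamoto \cite{Ok}, Sakai \cite{Sa} and Saito--Takebe--Terajima \cite{STT}.
The implication (3)$\Rightarrow$(2) is an application of the classical theory of Halphen pencils.

\subsection{Proof of Theorem \ref{main}}
In Section \ref{sec_resolution}, we define \emph{resolved} models, on which every point of a pole has one of two simple forms.
We show that every equation over $\overline{\bC(t)}$ has such a model (Proposition \ref{resolution}).
The theorem then rests on three propositions.

\begin{Prop}\label{propA}
Let $S$ be a resolved model.
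If $K_S+NP_S$ is big for some integer $N\geq1$, then $(L_\fp,\partial)$ is not Fuchs reducible for almost all $\fp$.
\end{Prop}

\begin{Prop}\label{propB}
Let $S$ be a model of an equation over $\overline{\bC(t)}$.
If $K_S+NP_S$ is not big for any $N\geq1$, then the equation is Fuchs reducible, or a Painlev\'e equation, or a Picard equation.
\end{Prop}

\begin{Prop}\label{propC}
A Painlev\'e or Picard equation is Fuchs reducible modulo almost all $\fp$, and is not Fuchs reducible over $\overline{\bC(t)}$.
\end{Prop}

The divisors $K_S+NP_S$ are a relative version of the adjoint divisors used by Pereira--Svaldi \cite{PS} to study foliations with algebraic leaves of bounded genus.

\begin{proof}[Proof of Theorem \ref{main}]
Assume (1), and choose a resolved model $S$.
By Proposition \ref{propA}, none of the divisors $K_S+NP_S$ is big, so Proposition \ref{propB} gives (3).

If the equation is Fuchs reducible, then the morphism $f$ spreads out, and its reductions satisfy Definition \ref{reducible} for almost all $\fp$.
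When $B$ is a point, this uses the fact that a minimal or ruled model of $S$ also spreads out, so that almost all reductions of $S$ are not of general type.
Together with Proposition \ref{propC}, this proves (3)$\Rightarrow$(2).
The implication (2)$\Rightarrow$(1) is clear.

The last assertion follows from Proposition \ref{propC}, because $L$ is rational over $k$ for a Painlev\'e equation and is not rational for a Picard equation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{consequences}]
Part (1) is immediate, and (3) holds because $L=k(y,y')$ is rational.
For the Painlev\'e equations, (2) is classical.
For a Picard equation, $G$ has no nonconstant regular functions, so its regular $1$-forms are invariant.
The Lie derivative along $\partial$ preserves these forms.
In linear coordinates $\zeta$ on the Lie algebra of $G$, the equation therefore reads $\zeta'=a(t)\zeta+b(t)$, with coefficients that are holomorphic away from a fixed finite set.
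This proves (2).
\end{proof}

\subsection{Outline of the paper}
Section \ref{sec_resolution} constructs resolved models.
Propositions \ref{propA}, \ref{propB} and \ref{propC} are proved in Sections \ref{sec_forms}, \ref{sec_classification} and \ref{sec_exceptions}, respectively.
Section \ref{sec_curvature} restates the result in terms of first integrals and $p$-curvature.

\section{Resolution of the poles}\label{sec_resolution}
In this section, we simplify the poles of an equation by blowing up points.
The result is an elementary relative of the reduction theorems for vector fields in dimension three \cite{CRS, MP}.
As in \cite{CRS}, we argue along a valuation, but we do not use these theorems.

\subsection{Inaccessible points and saddles}
Let $z$ be a $k$-rational point of a smooth model $S$, with local ring $(\cO_z,\fm_z)$ and regular parameters $x,y$.
The derivation $d/dt$ has a unique extension $\partial_t$ to $\cO_z$ that kills $x$ and $y$, and
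\begin{equation}\label{coordinates}
\partial=\partial_t+(\partial x)\,\partial_x+(\partial y)\,\partial_y.
\end{equation}
The same formula extends $\partial$ to the fraction field of $\widehat\cO_z=k[[x,y]]$.

\begin{Def}\label{points}
\begin{itemize}
\item[(1)] The point $z$ is \textbf{ordinary} if $z\notin P_S$, that is, if $\partial x,\partial y\in\cO_z$.
\item[(2)] It is \textbf{inaccessible} if there are $g\in\cO_z$ and $h\in\fm_z$ with $h\,\partial g=1$.
\item[(3)] It is an \textbf{$N$-saddle} if there are regular parameters $x,y$, an integer $a\geq1$ and $\lambda,\mu\in k$ such that
\[
x^a\partial x\in\mu x+x\fm_z,\qquad x^a\partial y\in\lambda y+(x,y^2),
\]
and $\lambda-n\mu\neq0$ for all integers $0\leq n\leq N$.
It is a \textbf{saddle} if these data can be chosen with $\lambda-n\mu\neq0$ for all $n\geq0$.
\end{itemize}
A model over $\overline{\bC(t)}$ is \textbf{resolved} if each of its closed points is ordinary, inaccessible, or a saddle.
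\end{Def}

Near an $N$-saddle, $P_S$ is defined by $x=0$.
No stable valuation ring dominates an inaccessible point.
A stable valuation ring that dominates a saddle must follow a fixed sequence of infinitely near points, by the next lemma.
The lemma holds in every characteristic.

\begin{Lem}\label{saddle}
Let $z$ be an $N$-saddle with $N\geq1$.
The blow-up of $z$ contains an $(N-1)$-saddle $z'$, with parameters $x,u$ satisfying $dx\wedge dy=x\,dx\wedge du$, such that every stable valuation ring of $L$ dominating $\cO_z$ also dominates $\cO_{z'}$.
\end{Lem}
\begin{proof}
Write $x^a\partial y\equiv\lambda y+cx$ modulo $\fm_z^2$.
After replacing $y$ by $y+cx/(\lambda-\mu)$, we may assume $c=0$.
Put $u=y/x$.
Since $\fm_z\cO_z[u]=x\cO_z[u]$, we have
\begin{equation}\label{new_saddle}
x^a\partial u\in(\lambda-\mu)u+x\cO_z[u].
\end{equation}
Hence the point $z'$ defined by $x=u=0$ is an $(N-1)$-saddle.

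Let $V$ be a stable valuation ring dominating $\cO_z$, with valuation $v$.
Stability gives $v(x^a\partial y)\geq v(x)$.
If $v(y)<v(x)$, then $x^a\partial y\in\lambda y+\fm_z^2$ has value $v(y)$, a contradiction.
So $u\in V$.
Stability now gives $v(x^a\partial u)>0$, and \eqref{new_saddle} shows that $v(u)>0$.
\end{proof}

\begin{Ex}\label{example}
For $\partial x=1$ and $\partial y=-y/x$, the origin is a saddle in characteristic zero.
Every exceptional curve obtained by iterating Lemma \ref{saddle} is a pole.
In characteristic $p$, we have $\partial(y/x^{p-1})=0$, so the curve created by the $(p-1)$-st blow-up is not a pole.
\end{Ex}

\subsection{Existence of resolved models}
In this subsection, $k=\overline{\bC(t)}$.

\begin{Lem}\label{chain}
Let $z_0$ be a closed point of a model, and for each $n\geq 0$ let $z_{n+1}$ be a closed point on the exceptional curve of the blow-up of $z_n$.
Then some $z_n$ is ordinary, inaccessible, or a saddle.
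\end{Lem}
\begin{proof}
Write $(\cO_n,\fm_n)$ for the local ring of $z_n$.
The union $V=\bigcup_n\cO_n$ is a valuation ring of $L$ with residue field $k$.
Its value group $\Gamma$ either has rank one or is $\bZ^2$ with the lexicographic order \cite{Ab}.
Let $v$ be the valuation.
If $g\in V$ and $\partial g\notin V$, then $g\in\cO_n$ and $1/\partial g\in\fm_n$ for large $n$, so $z_n$ is inaccessible.
We may therefore assume that $V$ is stable.

\medskip\noindent
\emph{Case 1: the maximal ideal of $V$ is generated by an element $x$.}
After discarding finitely many points, $x$ is a regular parameter of every $\cO_n$, and $\partial x\in\cO_0$.
We can choose second parameters $y_n$ with $y_{n+1}=y_n/x-c_n$, where $c_n\in k$.
Put
\[
u_0=y_0-\sum_{n\geq0}c_nx^{n+1},\qquad u_n=u_0/x^n.
\]
Then $\widehat\cO_n=k[[x,u_n]]$, and $y_n=u_n+h_n$ with $h_n\in xk[[x]]$.

Let $\widehat V=\bigcup_n\widehat\cO_n$.
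The extensions \eqref{coordinates} of $\partial$ are compatible with each other by the chain rule.
Since $\partial y_n\in V$ and $\partial h_n\in\widehat\cO_0$, we have $\partial u_n\in\widehat V$ for all $n$.
Setting every $u_n$ equal to zero defines a homomorphism
\[
\widehat V[1/x]\to k((x)),\qquad g\mapsto\bar g,
\]
which maps $\widehat V$ into $k[[x]]$.
For fixed $g$, we have $g-\bar g\in u_n\widehat\cO_n$ for all large $n$.

Differentiating $u_0=x^nu_n$ gives $\overline{\partial u_0}=x^n\,\overline{\partial u_n}\in x^nk[[x]]$ for every $n$.
Hence $\overline{\partial u_0}=0$.
It follows that $\alpha=\partial x/x$ and $\beta=\partial u_0/u_0$ both lie in $\widehat V[1/x]$.
Moreover,
\begin{equation}\label{case1}
\partial x=\alpha x,\qquad \partial y_n=(\beta-n\alpha)u_n+\partial h_n.
\end{equation}
If $\bar\alpha,\bar\beta\in k[[x]]$, then $z_n$ is ordinary for large $n$.

Otherwise, let $a\geq1$ be the larger of the pole orders of $\bar\alpha$ and $\bar\beta$.
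Let $\mu$ and $\lambda$ be their respective coefficients of $x^{-a}$.
For large $n$, \eqref{case1} gives
\[
x^a\partial x\in\mu x+x\fm_n,\qquad x^a\partial y_n\in(\lambda-n\mu)y_n+(x,y_n^2),
\]
first in $\widehat\cO_n$, and then in $\cO_n$ by faithful flatness.
Since $(\lambda,\mu)\neq(0,0)$, the element $\lambda-n\mu$ vanishes for at most one integer $n$.
So $z_n$ is a saddle for large $n$.

\medskip\noindent
\emph{Case 2: the maximal ideal of $V$ is not principal.}
Now $\Gamma$ is a dense subgroup of $\bR$.
For every $\epsilon>0$, the group $L^\times$ is generated by the elements $g$ with $0\leq v(g)<\epsilon$.
These elements satisfy $v(\partial g/g)>-\epsilon$, because $V$ is stable.
Logarithmic derivatives are additive, so
\begin{equation}\label{logarithmic}
v(\partial g)\geq v(g)\quad\text{for all }g\in L^\times.
\end{equation}

Suppose first that every $z_n$ with $n\geq n_0$ lies on two exceptional curves.
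Let $x,y$ be equations of the two curves at $z_{n_0}$.
Each later point has regular parameters that are Laurent monomials in $x$ and $y$.
By \eqref{logarithmic}, $\partial x/x$ and $\partial y/y$ lie in $\cO_n$ for large $n$, so $z_n$ is ordinary.

Suppose next that infinitely many $z_n$ lie on only one exceptional curve.
Fix $0\neq f\in\fm_0$ and $0\neq\omega\in\Omega^2_{L/k}$.
The derivation acts on forms by the Lie derivative, and we define $\delta\in L$ by $\partial\omega=\delta\omega$.
Since $V$ has rank one, the strict transform of any fixed curve misses $z_n$ for large $n$.
We can therefore choose $n$ such that:
\begin{itemize}
\item $z_n$ lies on exactly one exceptional curve, with equation $x=0$;
\item no other curve through $z_n$ is a pole, or occurs in the divisor of $f$, of $\omega$, or of $\delta$ (if $\delta\neq0$);
\item $\partial f/f\in\cO_n$.
\end{itemize}

There is a second parameter $y$ at $z_n$ with $v(y)\notin\bZ v(x)$.
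Indeed, as long as $v(y)=jv(x)$, we can increase $v(y)$ by subtracting $cx^j$ for some $c\in k$.
If this went on forever, then $x$ would generate $\fm_iV$ for all $i\geq n$, and we would be in Case 1.
Every other second parameter is a unit times $y$ plus a polynomial in $x$, modulo an arbitrarily high power of $x$.
So $y$ has the largest value among all second parameters.

Write
\[
\partial=\partial_t+x^{-a}(\xi\,x\partial_x+\eta\,\partial_y),\qquad\xi,\eta\in\cO_n,
\]
with $a\geq0$ minimal.
If $a=0$, then $z_n$ is ordinary.
Assume $a\geq1$, and let the subscript $0$ denote restriction to $x=0$, so that $(\xi_0,\eta_0)\neq(0,0)$.
We have $f=x^ie$, where $i\geq1$ and $e$ is a unit.
Restricting $x^a\partial f/f$ to $x=0$ gives
\[
i\,\xi_0+\eta_0\,(\partial_ye/e)_0=0.
\]
Hence $\eta_0\neq0$, and $\eta_0$ divides $\xi_0$.
By \eqref{logarithmic}, the element $\eta=x^a\partial y$ has larger value than $y$.
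It is therefore neither a unit nor a second parameter, so $\eta_0$ vanishes at $z_n$ to some order $r\geq2$.

Finally, write $\omega=x^je'\,dx\wedge dy$ with $e'$ a unit.
Then $x^a\delta\in\cO_n$, and
\[
(x^a\delta)_0=(j+1-a)\,\xi_0+\eta_0\,(\partial_ye'/e')_0+\partial_y\eta_0.
\]
This vanishes to order exactly $r-1\geq1$.
So $x^a\delta$ is a nonunit that is not divisible by $x$.
Then $\delta\neq0$, and $\delta$ vanishes along a second curve through $z_n$, contrary to the choice of $n$.
\end{proof}

\begin{Prop}\label{resolution}
Every equation over $\overline{\bC(t)}$ has a resolved model.
\end{Prop}
\begin{proof}
Call a closed point bad if it is not ordinary, not inaccessible, and not a saddle.
All but finitely many points of a pole are inaccessible, so each model has finitely many bad points.
Blow them all up, and repeat.
If the process did not stop, K\"onig's lemma would give an infinite sequence of infinitely near bad points.
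This contradicts Lemma \ref{chain}.
\end{proof}

\section{Pluricanonical forms modulo primes}\label{sec_forms}
In this section, we prove Proposition \ref{propA}.
Fix a resolved model $S$ and an integer $N\geq1$.
Write $S_\fp$ and $P_\fp$ for the reductions of $S$ and $P_S$.

The field $k_\fp$ is imperfect, so a model of $L_\fp$ need not be smooth.
We use two standard facts that hold for regular projective surfaces over any field.
First, any two birational surfaces are dominated by a third, through blow-ups of closed points.
Second, for such a blow-up $\pi$, with exceptional curve $E$, the canonical divisor is $\pi^*K+E$.
In particular, a pluricanonical form which is regular at a point is regular along every divisor centered at that point.

\begin{Lem}\label{regularity}
The following holds for almost all $\fp$.
For every $m\geq1$, every $\sigma\in H^0(S_\fp,m(K_{S_\fp}+NP_\fp))$ and every model $S'$ of $L_\fp$, the pluricanonical form $\sigma$ is regular on $S'\setminus P_{S'}$.
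\end{Lem}
\begin{proof}
The curve $P_S$ is covered by finitely many saddles and finitely many sets $\{h_j=0\}\subset W_j$.
Here $W_j\subset S$ is open, and $g_j,h_j\in\cO(W_j)$ satisfy $h_j\,\partial g_j=1$.
These data spread out.
For almost all $\fp$, their reductions cover $P_\fp$, and each saddle reduces to an $N$-saddle near which $P_\fp$ is defined by $x=0$.
The last assertion requires only finitely many elements $\lambda-n\mu$ to remain nonzero.
Fix such a $\fp$.

Let $E\subset S'$ be a prime divisor which is not a pole.
Then $V=\cO_{S',E}$ is a stable valuation ring.
If its center on $S_\fp$ is not in $P_\fp$, then $\sigma$ is regular at the center, and hence along $E$.
The center cannot lie in $\{h_j=0\}\subset W_j$, because we would have $g_j\in V$ and $\partial g_j\notin V$.

In the remaining case, the center is an $N$-saddle $z$.
Applying Lemma \ref{saddle} $N$ times, we find an infinitely near point $z^{(N)}$ dominated by $V$, with parameters $x,u$ such that $dx\wedge dy=x^N dx\wedge du$.
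For some $g\in\cO_z$, we have
\[
\sigma=g\,x^{-mN}(dx\wedge dy)^{\otimes m}=g\,(dx\wedge du)^{\otimes m}.
\]
Thus $\sigma$ is regular at $z^{(N)}$, and hence along $E$.
Since $S'$ is normal, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propA}]
By semicontinuity, $K_{S_\fp}+NP_\fp$ is big for almost all $\fp$.
Take such a $\fp$ for which Lemma \ref{regularity} also holds.
Let $f\colon S'\to B$ satisfy condition (1) of Definition \ref{reducible}, and let $C$ be its generic fiber.
Then $C$ is disjoint from $P_{S'}$, so every section of $m(K_{S_\fp}+NP_\fp)$ gives a regular section of $mK_{S'}|_C$.
For suitable $m$, the field $L_\fp$ is algebraic over the field generated over $k_\fp$ by the ratios of these sections.
Hence $K_{S'}|_C$ is big, and condition (2) fails.
\end{proof}

\section{Equations for which $K_S+NP_S$ is never big}\label{sec_classification}
In this section, we prove Proposition \ref{propB}.
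Except in Lemma \ref{pencil}, we have $k=\overline{\bC(t)}$.
A model $S$ is then the geometric generic fiber of a smooth projective family over a complex curve.
We write $\cS\to\Delta$ for the restriction of this family to a small disc around a general point, and $S_t$ for its fibers.
The derivation is a meromorphic vector field on $\cS$ lifting $d/dt$.

\subsection{Two lemmas on the poles}

\begin{Lem}\label{pencil}
Let $S$ be a model in any characteristic.
Let $D$ be a nef divisor with $D^2=0$, $D\cdot P_S=0$ and $D\cdot K_S\leq0$.
If $h^0(mD)\geq2$ for some $m\geq1$, then the equation is Fuchs reducible.
\end{Lem}
\begin{proof}
The moving part $M$ of $|mD|$ is nef and satisfies $M\cdot D=0$.
By the Hodge index theorem, $M$ is numerically a positive multiple of $D$.
In particular $M^2=0$, so $|M|$ has no base points.
The Stein factorization of the resulting morphism is a fibration over a curve.
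The poles lie in its fibers, and $K_S$ has degree at most zero on its generic fiber.
\end{proof}

\begin{Lem}\label{negative}
A connected component $Z$ of $P_S$ with negative definite intersection matrix contains a $(-1)$-curve.
\end{Lem}
\begin{proof}
Suppose not.
Let $\cZ\subset\cS$ be the corresponding family of curves.
There is an effective divisor with support $Z$ which has negative degree on every component of $Z$.
We can therefore apply the relative form of Grauert's contraction criterion \cite{KS}.
After shrinking $\Delta$, it gives a proper map $\rho\colon\cS\to\cY$ onto a normal complex space over $\Delta$, which contracts each $Z_t$ to a point and is an isomorphism outside $\cZ$.

The curve $\rho(\cZ)$ has codimension two, and no other pole meets $\cZ$.
By normality, $\partial$ extends to a holomorphic vector field on a neighborhood of $\rho(\cZ)$.
Near a point of this curve, its flow identifies $\cY$ with a product $Y\times\Delta$, on which $\partial=\partial/\partial t$.
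The surface $Y$ is normal.
Let $\widetilde Y\to Y$ be its minimal resolution.

Since $Z_t$ contains no $(-1)$-curve, $\rho$ restricts to the minimal resolution of each $Y\times\{t\}$.
The bimeromorphic map $\widetilde Y\times\Delta\dashrightarrow\rho^{-1}(Y\times\Delta)$ therefore induces an isomorphism on each fiber.
The fibers of its graph have additional components for only a discrete set of $t$.
Away from that set, the map is an isomorphism by Zariski's main theorem.
So $\partial$ is holomorphic at the general points of $\cZ$, a contradiction.
\end{proof}

\subsection{Reduction to three kinds of surfaces}

\begin{Prop}\label{three}
Assume the hypothesis of Proposition \ref{propB}, and suppose that the equation is not Fuchs reducible.
Then it has a model $S$ with $P_S\neq0$ of one of the following kinds.
\begin{itemize}
\item[(I)] $S$ is rational, and $P_S=\Supp D$ for a divisor $D\in|-K_S|$.
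Every component of $D$ is orthogonal to $K_S$, and $h^0(mD)=1$ for all $m\geq1$.
\item[(II)] $S=\bP(\cO\oplus\cN)$, where $\cN$ is a non-torsion line bundle of degree zero on an elliptic curve.
The curve $P_S$ is contained in the two disjoint sections.
\item[(III)] $S$ is the projectivization of the non-split extension of $\cO$ by $\cO$ on an elliptic curve, and $P_S$ is the section of square zero.
\end{itemize}
\end{Prop}
\begin{proof}
\emph{Step 1: a nef class orthogonal to the poles.}
Fix an ample divisor on $S$.
For each $N$, there is a nef real class $\theta_N$ of degree one with $\theta_N\cdot(K_S+NP_S)\leq0$.
These classes lie in a compact set.
A limit point $\theta$ is a nonzero nef class with
\begin{equation}\label{theta}
\theta\cdot P_S=0,\qquad\theta\cdot K_S\leq0.
\end{equation}
If we contract a $(-1)$-curve orthogonal to $\theta$, then $\theta$ descends and \eqref{theta} is preserved.
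We may thus assume that there is no such curve.
By \eqref{theta}, $K_S$ is not big.
Since the equation is not Fuchs reducible, it follows that $P_S\neq0$.

\emph{Step 2: a divisor of square zero.}
The intersection matrix of a connected component of $P_S$ is negative semidefinite, by the Hodge index theorem.
By Lemma \ref{negative}, it is not definite.
Its kernel is therefore spanned by a divisor $D$ with positive coprime coefficients.
This divisor is nef, has square zero, and is numerically a positive multiple of $\theta$.

By Lemma \ref{pencil}, $h^0(mD)=1$ for all $m\geq1$.
Riemann--Roch then excludes $K_S\cdot D<0$, so $K_S\cdot D=0$.
If $D$ is reducible, each of its components $E$ has negative square and is not a $(-1)$-curve, so $K_S\cdot E\geq0$.
Hence $K_S\cdot E=0$ for every component $E$ of $D$.

\emph{Step 3: the case where $K_S+D$ is not nef.}
By the cone theorem, $K_S+D$ is negative on a $K_S$-negative extremal ray.
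This ray is not spanned by a $(-1)$-curve, because such a curve would be orthogonal to $D$.
Also $S\neq\bP^2$, because $D^2=0$.
So $S$ is a $\bP^1$-bundle whose fiber $C$ satisfies $D\cdot C\leq1$.
The divisor $D$ contains no fiber, since $K_S\cdot C=-2$.
It is therefore a section, and it has genus one by adjunction.

Its normal bundle $\cN$ has degree zero.
If the corresponding rank two bundle splits, then $\cN$ is non-torsion, since $h^0(mD)=1$ for all $m$.
If it does not split, then $\cN$ is trivial.
Every pole other than $D$ is a complete curve in $S\setminus D$.
In the split case, the only such curve is the other section, because no nonzero power of $\cN$ has a nonzero section.
In the non-split case there is no such curve, because averaging it along the fibers would split the extension.
We obtain (II) or (III).

\emph{Step 4: the case where $K_S+D$ is nef.}
Since $(K_S+D)\cdot D=0$, we have $K_S\equiv cD$ for some rational number $c\geq-1$.
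Suppose $c\geq0$.
For a small rational $\epsilon>0$, the pair $(S,\epsilon D)$ is klt and $K_S+\epsilon D$ is nef.
By the abundance theorem for log surfaces \cite{Fu}, $K_S+\epsilon D$ is semiample.
Lemma \ref{pencil} then applies to a multiple of it, contrary to our assumption.

So $c<0$, and $S$ is birationally ruled with $K_S^2=0$.
It is either rational or a $\bP^1$-bundle over an elliptic curve $B$.

Consider the second case.
Here $D$ has degree $2/|c|\geq2$ over $B$.
The classes of $D$ and of a fiber span the cone of curves, so $S$ has no curve of negative square.
Thus $D$ is irreducible of arithmetic genus one, and $D\to B$ is an isogeny for suitable origins.
After base change along this isogeny, $D$ splits into at least two disjoint sections of square zero, which are permuted by translations.
Their normal bundles are isomorphic, because line bundles of degree zero are translation invariant.
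On the other hand, two disjoint sections have inverse normal bundles.
The pulled back surface is therefore $\bP(\cO\oplus\cN)$ with $\cN^{\otimes2}$ trivial.
So the pullback of $D$ has Iitaka dimension one, and then so does $D$.
This contradicts Step 2.

Hence $S$ is rational, and Riemann--Roch gives a divisor $D'\in|-K_S|$.
Numerical and linear equivalence agree on $S$, and no multiple of $D$ moves, so $D'=|c|D$.
The coefficients of $D$ are coprime and $|c|\leq1$, so $D'=D$.
A second connected component of $P_S$ would support a divisor linearly equivalent to a multiple of $D$, which is impossible.
We obtain (I).
\end{proof}

\subsection{The ruled cases}
We use the following observation here and in the next subsection.
Suppose that uncountably many fibers $S_t$ are isomorphic to members of a given projective family over a complex variety $M$.
Then $S$ is isomorphic to the member at some point of $M(k)$.
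Indeed, the scheme of isomorphisms has countably many components of finite type, so one of them dominates the base curve.

In particular, if all the $S_t$ for $t\in\Delta$ are isomorphic, then $S$ is \emph{constant}, that is, defined over $\bC$.
In that case $d/dt$ extends to a derivation $\partial_0$ of $L$ without poles on $S$, and $\partial-\partial_0$ is a regular vector field on $S\setminus P_S$.

\begin{Lem}\label{ruled}
Case (II) does not occur.
In case (III), the equation is a Picard equation.
\end{Lem}
\begin{proof}
Let $G$ be the complement of the two sections in case (II), and of the section in case (III).
It is a commutative algebraic group: an extension of the elliptic curve by $\bG_m$ in case (II), and the universal vector extension in case (III).
In both cases $\cO(G)=k$, so all regular $1$-forms and vector fields on $G$ are invariant.
The translation action of $G$ extends to $S$, so these vector fields are regular on $S$.
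If $S$ were constant, then $\partial=\partial_0+(\partial-\partial_0)$ would have no pole.
Hence $S$ is not constant.
In case (III), this means that the $j$-invariant is not constant, as required.

In case (II), the invariant $1$-forms span the Hodge subspace $F^1\subset H^1(G_t,\bC)$.
Moving compact $1$-cycles by the flow of $\partial$, we see that the Gauss--Manin connection acts on their classes by the Lie derivative along $\partial$.
This derivative preserves regular $1$-forms, so $F^1$ is flat.
The mixed Hodge structure on $H^1(G_t,\bZ)$ is therefore independent of $t\in\Delta$.
It determines the semi-abelian variety $G_t$ \cite[10.1]{De}, and hence the surface $S_t$.
So $S$ is constant, a contradiction.
\end{proof}

\subsection{The rational case}
We recall the facts that we need about spaces of initial conditions.

\begin{Thm}[\cite{Ok, Sa, STT}]\label{sakai}
Let $X$ be a smooth projective rational surface over $\bC$.
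Suppose that $|-K_X|$ consists of a single divisor $D$, and that every component of $D$ is orthogonal to $K_X$.
Let $\Omega$ be a $2$-form with divisor $-D$, and consider its periods on $H_2(X\setminus D,\bZ)$.
\begin{itemize}
\item[(1)] The periods are not all zero.
\item[(2)] If $D$ is reduced, the ratios of the periods determine $X$.
That is, in a family of such pairs of constant type over a disc, the fibers are isomorphic if these ratios are constant.
\item[(3)] If $D$ is not reduced, it has one of the types $D_4^{(1)},\dots,D_8^{(1)},E_6^{(1)},E_7^{(1)},E_8^{(1)}$.
Then $X$ is the compactified space of initial conditions $X(a,s)$ of the corresponding system in Definition \ref{exceptions}.
Here $s$ is the independent variable, and the parameters $a$ are ratios of periods.
\item[(4)] Every $X(a,s)$ satisfies the hypotheses above, and $h^0(mD)=1$ for all $m\geq1$.
For fixed $a$, the Painlev\'e vector field is regular on the family of complements $X(a,s)\setminus D$, but not on the family of compact surfaces $X(a,s)$.
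\end{itemize}\qed
\end{Thm}

\begin{Lem}\label{rational}
In case (I), the equation is a Painlev\'e equation.
\end{Lem}
\begin{proof}
Put $U=S\setminus D$, so that $\cO(U)=k$.
Let $\Omega$ be a $2$-form with divisor $-D$.

We first show that $U$ has no nonzero regular vector field.
Contracting such a field with $\Omega$ gives a regular $1$-form $\alpha$, and $d\alpha=c\,\Omega$ for some $c\in k$.
By Theorem \ref{sakai} (1), $\Omega$ is not exact, so $\alpha$ is closed.
The components of $D$ have linearly independent classes, because the kernel of their intersection matrix is spanned by $D\not\equiv0$.
As $S$ is rational, this gives $H^1_{\rm dR}(U)=0$.
Hence $\alpha=dg$ with $g\in\cO(U)=k$, and $\alpha=0$.

Next, $\partial$ has no pole on $U$, so $\partial\Omega=g\,\Omega$ for some $g\in\cO(U)=k$.
If we move a compact $2$-cycle $\gamma_t\subset U_t$ by the flow, then
\[
\frac{d}{dt}\int_{\gamma_t}\Omega=g(t)\int_{\gamma_t}\Omega.
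\]
The ratios of the periods are therefore constant.

If $D$ is reduced, then $S$ is constant by Theorem \ref{sakai} (2).
The vector field $\partial-\partial_0$ on $U$ vanishes, so $P_S=0$, a contradiction.
Thus $D$ is not reduced.
By Theorem \ref{sakai} (3), $S\simeq X(a,s)$ with $a$ and $s$ defined over $k$, and the parameters $a$ are constant.

Let $\partial_1$ be the derivation of $L$ obtained by pulling back the Painlev\'e system along $t\mapsto s(t)$.
It extends $d/dt$, and it has no pole on $U$ by Theorem \ref{sakai} (4).
So $\partial-\partial_1$ is a regular vector field on $U$, and $\partial=\partial_1$.
Finally, $s$ is not constant, because $P_S\neq0$.
\end{proof}

Proposition \ref{propB} now follows from Proposition \ref{three} and Lemmas \ref{ruled} and \ref{rational}.

\section{The Painlev\'e and Picard equations}\label{sec_exceptions}
In this section, we prove Proposition \ref{propC} as Lemmas \ref{modp} and \ref{char0}.
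For a Painlev\'e equation, let $S=X(a,s)$.
For a Picard equation, let $S\supset G$ be the ruled surface of case (III).
In both cases there is a nef divisor $D\in|-K_S|$, orthogonal to each of its components, such that
\begin{equation}\label{properties}
0\neq P_S\subset\Supp D,\qquad h^0(mD)=1\quad\text{for all }m\geq1.
\end{equation}
For a Painlev\'e equation, this is Theorem \ref{sakai} (4).
For a Picard equation, $D$ is twice the section $S\setminus G$.
Here $P_S\neq0$, because otherwise the flow would identify the fibers $S_t$, and the $j$-invariant would be constant.

\subsection{Reducibility modulo primes}

\begin{Lem}\label{modp}
For almost all $\fp$, the equation $(L_\fp,\partial)$ is Fuchs reducible.
\end{Lem}
\begin{proof}
We keep the letters $S$, $D$ and $G$ for the reductions, and let $p$ be the characteristic.
For almost all $\fp$, the poles still lie in $\Supp D$.
By Lemma \ref{pencil}, it suffices to show that $h^0(mD)\geq2$ for some $m$.
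We may check this over the algebraic closure of $k_\fp$.

In the Painlev\'e case, $D_{\rm red}$ is a tree of smooth rational curves, and the multiplicities of $D$ are at most $6$.
The line bundle $\cN=\cO_D(D)$ is trivial on $D_{\rm red}$.
It therefore comes from $H^1(D,1+\mathcal I)$, where $\mathcal I$ is the nilradical of $\cO_D$.
For $p\geq7$, this group is killed by $p$.
So $\cN$ has finite order, say $m$.

The divisor $D$ is an indecomposable curve of canonical type.
On such a curve, a line bundle of degree zero on every component has a nonzero section only if it is trivial \cite[\S2]{Mu}.
Since $\chi(\cN^{\otimes j})=0$, we obtain $H^\bullet(D,\cN^{\otimes j})=0$ for $0<j<m$.
The exact sequences
\[
0\to\cO_S((j-1)D)\to\cO_S(jD)\to\cN^{\otimes j}\to0
\]
now give $H^1(\cO_S((m-1)D))=H^1(\cO_S)=0$.
Taking $j=m$, we conclude that $h^0(mD)\geq2$.

In the Picard case, multiplication by $p$ on $G$ kills the subgroup $\bG_a$.
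Its image is therefore an elliptic curve $E\subset G$.
The group $G/E$ is a quotient of $\bG_a$ by a finite subgroup scheme, so it is an affine curve.
Hence $G$ has a nonconstant regular function, and $h^0(mD)\geq2$ for some $m$.
\end{proof}

\subsection{Irreducibility in characteristic zero}

\begin{Lem}\label{char0}
The equation $(L,\partial)$ is not Fuchs reducible.
\end{Lem}
\begin{proof}
Suppose that $f\colon S'\to B$ satisfies Definition \ref{reducible}.
Let $F$ be a fiber if $B$ is a curve, and an ample divisor on $S'$ if $B$ is a point.
Choose a model $S''$ dominating $S$ and $S'$, and let $D''$ and $F''$ be the pullbacks of $D$ and $F$.
Every pole of $S''$ either is contracted on $S$ or maps to a pole of $S$, so it is orthogonal to $D''$.
For the same reason, it is orthogonal to $F''$.

We have $D''\cdot F''>0$.
This is clear if $F$ is ample.
If $F$ is a fiber and $D''\cdot F''=0$, then a multiple of the nef divisor $D''$ is a sum of fibers, contrary to \eqref{properties}.
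Thus $D''+F''$ is nef and big, and $P_{S''}$ is negative definite.
Applying Lemma \ref{negative} repeatedly, we obtain a morphism $\pi\colon S''\to S_0$ to a smooth surface whose exceptional locus is exactly $P_{S''}$.
Moreover $D''=\pi^*D_0$, where $D_0=\pi_*D''$.

Let $\Omega$ be a $2$-form with $\Div_S\Omega=-D$.
The divisor $Z=\Div_{S''}\Omega+D''$ is effective and exceptional over $S$.
On the other hand,
\[
Z=\pi^*(\Div_{S_0}\Omega+D_0)+K_{S''/S_0}=\pi^*\pi_*Z+K_{S''/S_0},
\]
so $Z$ contains every pole of $S''$.
Hence every pole is exceptional over $S$, that is, $P_S=0$.
This contradicts \eqref{properties}.
\end{proof}

\section{First integrals and $p$-curvature}\label{sec_curvature}
In this section, we express the hypothesis of Theorem \ref{main} in terms of first integrals.
In characteristic $p$, the operator $\partial^p$ is a derivation of $L_\fp$ that kills $k_\fp$.
It is called the $p$-curvature.
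When it does not vanish, the bound on the genus is automatic.

\begin{Cor}\label{integrals}
Suppose that the following conditions hold for a Zariski dense set of $\fp$.
\begin{itemize}
\item[(1)] The $p$-curvature is nonzero.
\item[(2)] There is $H\in L_\fp$ with $\partial H=0$ such that $L_\fp$ is the function field of a smooth projective geometrically connected curve $C$ over $k_\fp(H)$.
\item[(3)] The curve $C$ satisfies Fuchs's condition: all of its local rings are stable.
\end{itemize}
Then the equation is Fuchs reducible, or a Painlev\'e equation, or a Picard equation.
\end{Cor}
\begin{proof}
The derivation $\partial^p$ kills $k_\fp(H)$ and preserves the local rings of $C$.
It is therefore a nonzero regular vector field on $C$, so $C$ has genus at most one.
A model on which $H$ is a morphism to $\bP^1$ now satisfies Definition \ref{reducible}, and Theorem \ref{main} applies.
\end{proof}

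\begin{Rem}
Corollary \ref{consequences} (1) has no analogue for the vanishing of the $p$-curvature.
For example, for odd $p$ the $p$-curvature of $ty'=\sqrt2\,y$ vanishes exactly when $2$ is a square modulo $p$.
Theorem \ref{main} does not address the conjecture of \cite{ESBT, Bo}.
We also make no claim about first integrals whose level curves violate Fuchs's condition, or about equations of order greater than two.
\end{Rem}

\end{document}
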